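# Colorful Rearrangements with Application to the Chromatic Index of Hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chromatic index of a hypergraph is the least number of matchings that cover its edges. Pippenger and Spencer prove that $(1+o(1))D$ matchings suffice for a $k$-uniform hypergraph of maximum degree $D$ in which any two edges share at most one vertex. In 1997, Alon and Kim conjectured that $(t-1+1/t+o(1))D$ matchings suffice if any two edges share at most $t$ vertices. We prove their conjecture for $t=2$ and for $t=k$, and hence for all $3$-uniform hypergraphs. The case $t=k$ restricts nothing, and it extends Shannon's edge coloring theorem asymptotically to hypergraphs. For the remaining values of $t$ we prove the bound $(t+o(1))D$, whose leading constant is independent of $k$.

Our approach resembles the rearrangement behind the colorful Steinitz Lemma of Oertel, Paat, and Weismantel. We first balance the rows of a table by making separate choices on small blocks of columns, and then we apply a classical theorem to the rows.

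## 1 Introduction.

Let $H$ be a finite hypergraph in which parallel edges are allowed. The **degree** of a set of vertices is the number of edges that contain it. We say that $H$ is **$k$-uniform** if every edge has $k$ vertices. A **matching** is a set of pairwise disjoint edges, and the **chromatic index** $\chi'(H)$ is the least number of matchings that cover all edges.

If $H$ is $k$-uniform with maximum degree $D$, then greedy coloring gives $\chi'(H)\le kD$. Pippenger and Spencer remove the factor $k$ when pairs of vertices have small degree. The form below, which needs no lower bound on the degrees, also follows from Kahn's list version [11].

**Theorem 1 (Pippenger and Spencer [19]).** *For every $k\ge2$ and $\epsilon>0$ there exist $\delta_0>0$ and $D_0$ such that the following holds for $D\ge D_0$. If $H$ is $k$-uniform, every vertex has degree at most $D$, and every pair of vertices has degree at most $\delta_0D$, then $\chi'(H)\le(1+\epsilon)D$.*

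In this paper, we allow larger overlaps. A hypergraph is **$t$-simple** if any two of its edges share at most $t$ vertices. Set
$$c_t:=t-1+\frac1t.$$
Alon and Kim [1] conjecture that, for fixed $k\ge t\ge1$, every $k$-uniform $t$-simple hypergraph of maximum degree $D$ satisfies $\chi'(H)\le(c_t+o(1))D$ as $D\to\infty$.

The constant $c_t$ is best possible whenever there is a projective plane of order $t-1$; for $t=2$ we use a triangle. Indeed, replace every line by $D/t$ copies and add $k-t$ private vertices to each copy. This yields $c_tD$ pairwise intersecting edges.

Our first result bounds $\chi'(H)/D$ independently of $k$.

**Theorem 2.** *Let $k\ge t\ge2$. Set $a_2:=3/2$ and $a_t:=t$ for $t\ge3$. For every $\epsilon>0$ there exist $\delta>0$ and $D_0$ such that the following holds for $D\ge D_0$. If $H$ is $k$-uniform, every vertex has degree at most $D$, and every set of $t+1$ vertices has degree at most $\delta D$, then*
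$$\chi'(H)\le(a_t+\epsilon)D.$$

Our second result makes no assumption on the overlaps.

**Theorem 3.** *For every $k\ge2$ and $\epsilon>0$ there exists $D_0$ such that every $k$-uniform hypergraph $H$ of maximum degree at most $D$, where $D\ge D_0$, satisfies*
$$\chi'(H)\le\left(k-1+\frac1k+\epsilon\right)D.$$

In a $t$-simple hypergraph, every set of $t+1$ vertices has degree at most one. Thus, Theorems 1 to 3 give the following.

**Corollary 1.** *The Alon–Kim conjecture holds for $t=2$ and for $t=k$. In particular, it holds for $k=3$ and every $t$.*

We do not settle the conjecture for $3\le t<k$, where Theorem 2 exceeds the conjectured constant by $1-1/t$. Also, our proof of Theorem 3 uses compactness and gives no explicit $D_0$.

Theorem 1 settles the case $t=1$, and Shannon [20] proves $\chi'(H)\le 3D/2$ for $k=2$. Alon and Kim verify their conjecture for intersecting hypergraphs. The case $t=k$ appears, without the error term, in the work of Füredi, Kahn, and Seymour [10], who prove its fractional version. The weaker hypothesis in Theorem 2 was proposed by Kahn; see the survey [14]. Kahn and Kayll [13] treat the related problem of finding one small cover when triples have small degree.

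To our knowledge, all cases with $k\ge3$ and $t\ge2$ were open. For $k=3$, the best bounds that we know are $2.3581D$ for $t=2$ and $2.6791D$ for $t=3$, due to Frederickson, Hao, and Kelly [9]; we quote these constants from memory and do not use them. Corollary 1 replaces them by the optimal constants $3/2$ and $7/3$.

We prove Theorem 2 in Section 2 and Theorem 3 in Section 3.

### 1.1 An Application of Colorful Rearrangements to Edge Coloring.

Consider a table whose entries are vectors of norm at most one in $\mathbb R^d$ and sum to zero. Oertel, Paat, and Weismantel [18] show that each column can be permuted so that every initial segment of rows has a sum of norm at most $40d^5$. Bárány [3] improves the bound to $4d-2$. The proof in [18] has two stages. First, a few rows at a time exchange their entries on blocks of columns, until every row sum is close to the average with an error independent of the number of columns. Second, the classical Steinitz Lemma is applied to the rows.

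Our proof of Theorem 2 has two similar stages, with Theorem 1 as the classical result. The bound of [18] does not apply, because our dimension grows with $H$.

We break every edge into *clusters* of strongly overlapping vertices. Our table has a column for each cluster and a row for each group of colors. A row switches on a family of disjoint clusters, and it may color an edge only if it switches on all clusters of that edge. For $t=2$, Shannon's theorem produces a table with the correct column sums, but its rows may switch on the wrong combinations. We repair this by exchanging two rows independently on short blocks of columns. Afterwards, a cluster finds close to the average number of its edges usable in almost every row.

For $t=k$ such exchanges can involve unboundedly many columns. We instead construct matchings from local rules, and we balance these across the rows.

Several ideas come from earlier work. Removing random matchings in batches follows Kahn [12], and our exchange step is a truncated form of swap rounding [7]. The counting in Section 3.3 is a local form of the extreme point arguments in [6, 10]. Section 3.4 uses the local ratio method [4, 6]. The random walk in Section 3.2 resembles that of Lovett and Meka [17], and the duality in Section 3.1 is similar in spirit to Elek's [8].

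## 2 A Colorful Version of the Pippenger–Spencer Theorem.

We need two selection lemmas whose errors do not depend on the size of the input. The first is the argument of Beck and Fiala [5], with fractional entries counted as in the proof of [18, Theorem 3].

**Lemma 1.** *Let $\mathbf z=(z_{e,i})$ be a finite nonnegative array with $\sum_i z_{e,i}=1$ for each $e$. Let $\mathcal F$ be a family of sets of positions $(e,i)$, with each position in at most $h\ge1$ sets. We can round $\mathbf z$ to a $\{0,1\}$-array so that zero entries stay zero, each $e$ has exactly one entry equal to $1$, and the sum over each set in $\mathcal F$ changes by at most $2h$.*

*Proof.* Suppose there are $n>0$ fractional entries. Call a set in $\mathcal F$ active if it contains more than $2h$ of them. Fewer than $n/2$ sets are active, and at most $n/2$ indices $e$ have a fractional entry. Hence, some nonzero perturbation of the fractional entries preserves the sum for every $e$ and for every active set. Follow it until another entry is integral, and repeat. The sum over a set changes only after the set becomes inactive, and then by at most $2h$. ∎

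**Lemma 2.** *Fix $\epsilon>0$ and $K\ge1$. Let $D$ be sufficiently large and $T\ge\log^2D$. Suppose that independent random variables are divided into $T$ classes. For each $a$ in a finite set, let $g_a=\sum_{s=1}^Tg_{a,s}$, where $g_{a,s}\in[0,K]$ depends only on class $s$. If each $g_a$ shares variables with at most $D^K$ of the other sums, then some outcome satisfies $g_a\ge\mathbb E g_a-\epsilon T$ for every $a$.*

*Proof.* By Hoeffding's inequality, each condition fails with probability at most $\exp(-2\epsilon^2T/K^2)$, which is less than $1/(4D^K)$ for large $D$. Apply the Lovász Local Lemma [2]. ∎

The distance between two edges is their distance in the line graph. We give the edges independent uniform **labels** in $[0,1]$; one label supplies as many independent coins as we need. A random matching is **$R$-local** if the membership of each edge is determined by the labels within distance $R$ of it.

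**Lemma 3.** *For all $t\ge2$, $d\ge1$, and $\epsilon>0$ there exists $R$ with the following property. Every hypergraph with nonempty edges of size at most $t$ and maximum degree at most $d$ has an $R$-local random matching that contains each edge with probability at least $(1-\epsilon)/(a_td)$.*

*Proof.* For $t\ge3$, select each edge whose label is the smallest among the at most $td$ edges that meet it.

Let $t=2$. Add a private vertex to each edge of size one. By Shannon's theorem [20], the edges can be partitioned into $q=\lfloor3d/2\rfloor$ matchings $M_1,\dots,M_q$. Set $L_1:=M_1$. For $i\ge2$, the union $L_{i-1}\cup M_i$ consists of paths and even cycles. Delete each of its edges independently with probability $\beta$, and then delete all components with more than $2\lambda$ edges. On each remaining component, independently keep the edges of $M_i$ with probability $1/i$ and those of $L_{i-1}$ otherwise. Call the resulting matching $L_i$.

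An edge is deleted with probability at most $\beta+2(1-\beta)^\lambda$. Choose $\beta$ and then $\lambda$ so that this is at most $\epsilon/q$. An edge of $M_i$ then belongs to $L_q$ with probability at least
$$\left(1-\frac\epsilon q\right)^q\cdot\frac1i\cdot\prod_{j=i+1}^q\frac{j-1}{j}\ \ge\ \frac{1-\epsilon}{q}.$$
We take the coin of a component from its first edge in a fixed order. Then $L_q$ is $q(2\lambda+1)$-local. ∎

*Proof of Theorem 2.* Set $a:=a_t$ and $J:=\lceil k^2/\epsilon\rceil$, and take $\delta_0$ from Theorem 1. It suffices to prove $\chi'(H)\le(a+O(\epsilon))D$ for small $\epsilon$, where $O(\cdot)$ depends only on $k$. A *constant* is a number that depends only on $k$, $t$, and $\epsilon$.

We define graphs $G_1\subseteq\dots\subseteq G_{J+1}$ on the vertices of $H$, each with maximum degree bounded by a constant. The graph $G_1$ has no edges. Suppose that $G_j$ is defined, where $j\le J$. We omit $j$ from the notation until Step 4.

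A **cluster** is a nonempty set of at most $k$ vertices that induces a connected subgraph of $G_j$. Each vertex lies in at most $b$ clusters, where $b$ is an integer constant. For an edge $e$ of $H$, let $\mathcal C(e)$ be the partition of $e$ into the components of $G_j[e]$. Let $d_C$ be the number of edges $e$ with $C\in\mathcal C(e)$. Thus, $\sum_{C\ni v}d_C\le D$ for every vertex $v$. We choose $\delta\le\epsilon/b$ for each of the $J$ values of $b$. Then $d_C\le\epsilon D/b$ whenever $|C|>t$.

*Step 1. A random row.* Form a hypergraph with $\lceil bd_C/(\epsilon D)\rceil+1$ copies of each cluster $C$ with $|C|\le t$. Its degrees are at most $\lfloor b/\epsilon\rfloor+2b$. Let $M'$ be its $R$-local random matching from Lemma 3. Independently, mark each cluster with more than $t$ vertices with probability $2\epsilon/b$.

Let $\mathcal M$ consist of the marked clusters and the clusters with a copy in $M'$, except for those that meet a different marked cluster. The members of $\mathcal M$ are pairwise disjoint. A cluster meets at most $kb$ clusters, so the exception applies with probability at most $2k\epsilon$. Hence, every cluster satisfies
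$$p_C:=\Pr[C\in\mathcal M]\ \ge\ (1-O(\epsilon))\frac{d_C+\epsilon D/b}{aD}\ \ge\ p:=\frac{\epsilon}{2ab}.\tag{1}$$

Place each label and each mark at a vertex of its cluster. The event $C\in\mathcal M$ then depends only on variables within $G_j$-distance $L:=k(R+1)$ of $C$. Let $\Lambda$ be a constant bound on the size of a ball of radius $2L$ in $G_j$.

*Step 2. The next graph.* Choose a constant $\gamma>0$ such that
$$\frac{k\Lambda b^2}{\epsilon^2p^{2k}}\,\gamma\le\frac{\epsilon p^k}{k}\qquad\text{and}\qquad\frac{\gamma}{p^{k}}\le\frac{\delta_0}{2}.\tag{2}$$
Join two vertices in $G_{j+1}$ if their $G_j$-distance is at most $2L$, or if at least $\gamma D$ edges of $H$ contain both. The maximum degree of $G_{j+1}$ is at most $\Lambda+k/\gamma$.

Call an edge $e$ **clean** if $G_{j+1}[e]=G_j[e]$. Two vertices in different clusters of a clean edge have $G_j$-distance greater than $2L$, and they lie together in fewer than $\gamma D$ edges. In particular, the events $C\in\mathcal M$ for $C\in\mathcal C(e)$ are mutually independent.

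*Step 3. Balancing the row.* For a clean edge $e$ and $C\in\mathcal C(e)$, define
$$X_e:=\prod_{C'\in\mathcal C(e)}\frac{\mathbf 1[C'\in\mathcal M]}{p_{C'}}\qquad\text{and}\qquad X_{e,C}:=\prod_{C'\in\mathcal C(e)\setminus\{C\}}\frac{\mathbf 1[C'\in\mathcal M]}{p_{C'}}.$$
Both variables have mean $1$ and lie in $[0,p^{-k}]$. Let $Y_C$ be the sum of $X_{e,C}$ over the clean edges with $C\in\mathcal C(e)$. Then $\mathbb EY_C\le d_C$.

Two terms $X_{e,C}$ and $X_{e',C}$ are independent unless some $u'\in e'\setminus C$ is within $G_j$-distance $2L$ of $e\setminus C$. Given $e$, there are at most $k\Lambda$ choices of $u'$. Each lies in fewer than $\gamma D$ of the edges $e'$ in the sum. Therefore,
$$\operatorname{Var}Y_C\le k\Lambda\gamma p^{-2k}D^2.$$

Call $C$ overloaded if $Y_C>d_C+\epsilon D/b$. By Chebyshev's inequality and (2), this has probability at most $\epsilon p^k/k$. Set $W_e:=X_e$ if $e$ is clean and has no overloaded cluster, and set $W_e:=0$ otherwise. We obtain the following properties from (1) and (2):

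i) $\mathbb EW_e\ge1-\epsilon$ for every clean edge $e$.

ii) For every outcome and every cluster $C$,
$$\sum_{e:\,C\in\mathcal C(e)}W_e\le\frac{d_C+\epsilon D/b}{p_C}\le(1+O(\epsilon))aD.$$

iii) For every outcome and all clusters $C\ne C'$,
$$\sum_{e:\,C,C'\in\mathcal C(e)}W_e\le\gamma Dp^{-k}\le\frac{\delta_0D}{2}.$$

*Step 4. Coloring the rows.* For each $j\le J$, take $T:=\lceil\log^2D\rceil$ independent copies of this experiment. We refer to copy $s$ as row $(j,s)$. The variable $W_e$ depends only on variables within $G_j$-distance $L$ of an edge that meets $e$. Hence, it shares variables with at most $D^4$ others when $D$ is large. By Lemma 2 and i), we can fix the rows so that
$$\sum_{s=1}^TW_{e,j,s}\ge(1-2\epsilon)T$$
whenever $e$ is clean for $j$.

A pair of vertices enters the chain $G_1\subseteq\dots\subseteq G_{J+1}$ at most once. Thus, each edge is clean for all but at most $\binom k2$ values of $j$, and
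$$Z_e:=\sum_{j,s}W_{e,j,s}\ge(1-3\epsilon)JT.$$

Apply Lemma 1 to the array $(W_{e,j,s}/Z_e)$. We use one set for each row and cluster, and one for each row and pair of clusters, so we may take $h=k^2$. This assigns every edge to a row that contains all of its clusters.

Fix a row. Replace each assigned edge by its set of clusters, and add private vertices to restore the size $k$. The clusters of the row are disjoint, so this does not change which edges meet. By ii) and iii), and because $D/T\to\infty$, the new hypergraph has vertex degrees at most $D'$ and pair degrees at most $\delta_0D'$, where
$$\frac{aD}{JT}\le D'\le(1+O(\epsilon))\frac{aD}{JT}.$$
Theorem 1 colors it with $(1+\epsilon)D'$ colors. Separate palettes for the $JT$ rows use $(a+O(\epsilon))D$ colors in total. ∎

## 3 A proof of Theorem 3.

Write $c:=c_k$. In this section, we replace the factor $k$ in Lemma 3 by $c$, at the price of averaging over finitely many rules. Different rules may favor different clusters of one edge, which is why this does not improve Theorem 2.

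A **local rule** assigns a matching $\mathcal A(H)$ to every labeled $k$-uniform hypergraph $H$ of maximum degree at most $d$, finite or countable. We require that, for some $R$, the membership of an edge is a Borel function of the isomorphism type of its labeled ball of radius $R$.

**Proposition 1.** *For all $k\ge2$, $d\ge1$, and $\eta\in(0,1)$ there are local rules $\mathcal A_1,\dots,\mathcal A_N$ such that*
$$\frac1N\sum_{i=1}^N\Pr[e\in\mathcal A_i(H)]\ge\frac{1-\eta}{cd}$$
*for every $k$-uniform hypergraph $H$ of maximum degree at most $d$ and every edge $e$ of $H$.*

We first deduce Theorem 3. The subsections that follow establish the proposition.

*Proof of Theorem 3.* Let $\epsilon$ be small. Choose $d$ so that a binomial variable with mean at most $(1-\epsilon)d$ is at least $d$ with probability at most $\epsilon/k$. Take the rules from Proposition 1 with $\eta=\epsilon$.

Let $D$ be large and $T:=\lceil\log^2D\rceil$. By Lemma 1, we can partition the edges into hypergraphs $H_1,\dots,H_T$ of maximum degree at most $D_1:=D/T+2k$. Set $p:=(1-\epsilon)d/D_1$.

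Perform the following independently for each $s\le T$ and $i\le N$. Sample each edge of $H_s$ with probability $p$. Discard the edges that contain a vertex lying in more than $d$ sampled edges. Apply $\mathcal A_i$ to the surviving edges to obtain a matching $M_{s,i}$.

An edge $e$ of $H_s$ survives with probability at least $(1-\epsilon)p$. The law of the surviving hypergraph does not depend on $i$. Hence, for large $D$,
$$\Pr\Big[e\in\bigcup_iM_{s,i}\Big]\ \ge\ (1-\epsilon)^2\frac{pN}{cd}-N^2p^2\ \ge\ (1-4\epsilon)\frac{NT}{cD}.$$

Let $g_{v,s}\in[0,N]$ count the edges of $\bigcup_iM_{s,i}$ that contain $v$. The sum $\sum_sg_{v,s}$ involves only edges within a bounded distance of $v$, so Lemma 2 applies. We obtain $NT$ matchings whose removal leaves every vertex $v$ with degree at most
$$\deg(v)\left(1-(1-4\epsilon)\frac{NT}{cD}\right)+\epsilon T\ \le\ D-\big(1-(4+c)\epsilon\big)\frac{NT}{c}.$$

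Repeat with the new degree bound until it falls below a constant, and color the rest greedily. This uses at most $cD/(1-(4+c)\epsilon)+O(1)$ colors. Since $\epsilon$ is arbitrary, the theorem follows. ∎

### 3.1 Weighting the edges

Set $\epsilon:=\eta/10$ and $\alpha:=(1-\eta)/(cd)$. Write $\Gamma(e)$ for the set of edges that meet $e$, including $e$ itself.

Let $\mathcal X$ be the space of isomorphism classes of pairs $(H,o)$, where $H$ is a connected $k$-uniform hypergraph of maximum degree at most $d$ and $o$ is a root edge. Two pairs are close if they agree on a large ball around the root. There are finitely many balls of each radius, so $\mathcal X$ is compact. For a local rule $\mathcal A$, the function $g_{\mathcal A}(H,o):=\Pr[o\in\mathcal A(H)]$ is continuous. We will prove:

$$\text{for every Borel probability measure }\nu\text{ on }\mathcal X,\text{ some local rule has }\int g_{\mathcal A}\,d\nu>\alpha.\tag{3}$$

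Statement (3) implies Proposition 1. Suppose that no convex combination of the functions $g_{\mathcal A}$ exceeds $\alpha$ everywhere. Separate their convex hull from the open convex set $\{g\in C(\mathcal X):g>\alpha\}$. The separating functional is positive, so after scaling it is a probability measure that violates (3). Thus, a suitable combination exists. By compactness we may make its coefficients rational, and repeating rules makes them equal.

Fix $\nu$. Let $\nu_j$ be the law obtained by moving the root $j$ times, each time to a uniformly random member of $\Gamma(o)$. Set
$$\zeta:=\frac{\epsilon}{cd}\qquad\text{and}\qquad\nu':=(1-\zeta)\sum_{j\ge0}\zeta^j\nu_j.$$
The total variation distance between $\nu$ and $\nu'$ is at most $\zeta$. Let $\mu$ be the law of a sample from $\nu'$ with independent uniform labels. All expectations below refer to $\mu$.

The labels are almost surely distinct, so different roots of one labeled hypergraph are different points. Changing the root is therefore a countable Borel equivalence relation. By the choice of $\nu'$, the set of all rerootings of a $\mu$-null set is $\mu$-null.

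Such a measure has a Radon–Nikodym cocycle [15, Section 8]. That is, outside an invariant null set, there is a positive Borel function $\rho$ on pairs of edges of a labeled hypergraph with $\rho(e,f)\rho(f,g)=\rho(e,g)$ and
$$\mathbb E\sum_fF(o,f)=\mathbb E\sum_fF(f,o)\rho(o,f)$$
for every nonnegative Borel function $F$.

Set $w(f):=\rho(o,f)$. Moving the root multiplies $w$ by a constant. Call a quantity **homogeneous** if it is a Borel function of the labeled hypergraph and $w$, does not otherwise use the root, and scales linearly with $w$. For a homogeneous function $g$ on edges, write $\langle g\rangle:=\mathbb Eg(o)$. For a homogeneous function $F$ on pairs of edges, the last identity becomes
$$\Big\langle\sum_fF(\cdot,f)\Big\rangle=\Big\langle\sum_fF(f,\cdot)\Big\rangle.\tag{4}$$
This holds if $F\ge0$ or if $\langle\sum_f|F(\cdot,f)|\rangle<\infty$. When $\nu$ is supported on one finite hypergraph, (4) is just a change in the order of summation.

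### 3.2 Sparsifying the fractional matching

For a set $U$ of edges, let $\mathbf A_U$ be the vertex–edge incidence operator on $\ell^2(U)$. It satisfies $\|\mathbf A_U\|^2\le kd$. For $\tau>0$ and $e\in U$, define
$$r_U(e):=\tau\big[(\tau\mathbf I+\mathbf A_U^\top\mathbf A_U)^{-1}\big]_{ee}=\tau\sup_{\mathbf z\in\ell^2(U)}\big(2z_e-\tau\|\mathbf z\|^2-\|\mathbf A_U\mathbf z\|^2\big).$$
The second expression shows that $r_U(e)$ cannot increase when $U$ shrinks. Small values of $r_U$ replace the linear independence of columns at a vertex of the fractional matching polytope.

**Lemma 4.** *There exist $\tau>0$, a set $S$ of edges, and a vector $\mathbf y\ge\mathbf 0$ supported on $S$, where $S$ and $\mathbf y$ are Borel functions of the labeled hypergraph, such that*

i) *$\sum_{e\ni v}y_e\le1$ for every vertex $v$.*

ii) *$\mathbb Ey_o\ge(1-4\epsilon)/d$.*

iii) *$r_U(e)\le\epsilon$ whenever $e\in U\subseteq S$.*

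*Proof.* Set $\beta:=\epsilon/d$, $K:=27d/\epsilon^2$, and $\tau:=\epsilon^3/(6kKd)$. By the Weierstrass theorem, there is a polynomial $\phi$ with
$$\frac{\tau}{\tau+s}\le\phi(s)^2\le\frac{2\tau}{\tau+s}\qquad\text{for }s\in[0,kd].$$
The absolute row sums of $\phi(\mathbf A_U^\top\mathbf A_U)$ are bounded by a number $B$ that does not depend on $H$ or $U$. Choose $m$ so large that $h:=\sqrt{K/m}$ satisfies $hB\le\beta$.

Start with $y^0_e:=1/d$. For $i=0,\dots,m-1$, set
$$S_i:=\{e:\beta\le y_e^i\le2\},\qquad\mathbf z^i:=\phi(\mathbf A_{S_i}^\top\mathbf A_{S_i})\,\boldsymbol\xi^i,\qquad\mathbf y^{i+1}:=\mathbf y^i+h\mathbf z^i.$$
Here $\boldsymbol\xi^i$ consists of fresh independent signs on $S_i$, taken from the labels, and $\mathbf z^i$ vanishes outside $S_i$. Every coordinate of $\mathbf y^i$ is a martingale with values in $[0,3]$.

Conditionally on the past, $z^i_e$ has variance at least $r_{S_i}(e)$ for $e\in S_i$. Also, $\sum_{e\ni v}z_e^i$ has variance at most $\max_ss\phi(s)^2\le2\tau$. Since $\mathbb E(y_o^m)^2\le9$ and $mh^2=K$, some $i<m$ satisfies
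$$\mathbb E\big[\mathbf 1[o\in S_i]\,r_{S_i}(o)\big]\le9/K.$$
Fix this $i$. The load $\sum_{e\ni v}y_e^i$ of a vertex has mean at most $1$ and variance at most $2\tau K$.

Let $S$ consist of the edges $e\in S_i$ with $r_{S_i}(e)\le\epsilon$ whose vertices all have load at most $1+\epsilon$. An edge with $y_e^i>2$ fails the load condition. By the inequalities of Markov and Chebyshev,
$$\mathbb E\big[y_o^i\,\mathbf 1[o\notin S]\big]\le\beta+\frac{27}{K\epsilon}+\frac{6k\tau K}{\epsilon^2}=\frac{3\epsilon}{d}.$$
The vector $\mathbf y:=\mathbf y^i\mathbf 1_S/(1+\epsilon)$ satisfies i) and ii). Property iii) follows from the monotonicity of $r_U$. ∎

### 3.3 Finding cheap edges

We keep $S$, $\mathbf y$, and $\tau$ from Lemma 4.

**Lemma 5.** *Let $u$ be homogeneous with $0\le u\le w\mathbf 1_S$, and define*
$$\kappa(e):=\sum_{f\in\Gamma(e)}y_f\min\{u(e),u(f)\}.$$
*Then $\langle\kappa\rangle\le(c+\epsilon)\langle u\rangle$.*

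*Proof.* Let $U\subseteq S$. For $v\in e\in U$, define
$$\ell_U(v):=\sum_{f\in U:\,v\in f}y_f\qquad\text{and}\qquad\pi_U(e,v):=\big[\mathbf A_U(\tau\mathbf I+\mathbf A_U^\top\mathbf A_U)^{-1}\big]_{ve}.$$
We have $|\pi_U(e,v)|\le\tau^{-1/2}$. Moreover,
$$\sum_{v\in e}\pi_U(e,v)=1-r_U(e)\ge1-\epsilon\qquad\text{and}\qquad\sum_{e\in U:\,v\in e}\pi_U(e,v)\le1.$$
The second sum is a diagonal entry of $\mathbf A_U(\tau\mathbf I+\mathbf A_U^\top\mathbf A_U)^{-1}\mathbf A_U^\top$, which has norm at most one. Set
$$\sigma_U(e,v):=1-\ell_U(v)+\frac{k-1}{k}\big(y_e-\pi_U(e,v)\big).$$

If $v$ lies in an edge of $U$, then $\ell_U(v)\le1$ gives
$$\sum_{e\in U:\,v\in e}\sigma_U(e,v)\ \ge\ 1-\ell_U(v)+\frac{k-1}{k}\big(\ell_U(v)-1\big)\ \ge\ 0.\tag{5}$$
For $e\in U$, the sum $\sum_{v\in e}\ell_U(v)$ counts $y_e$ exactly $k$ times, and it counts every other edge of $\Gamma(e)\cap U$ at least once. Since $c=k-(k-1)/k$, it follows that
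$$\sum_{v\in e}\sigma_U(e,v)\ \le\ c+\epsilon-\sum_{f\in\Gamma(e)\cap U}y_f.\tag{6}$$

Now take the level sets $U_\theta:=\{f:u(f)>\theta\}$, and define the homogeneous quantity
$$\sigma(e,v):=\int_0^{u(e)}\sigma_{U_\theta}(e,v)\,d\theta.$$
Integrating (5) and (6) yields
$$\sum_{e\ni v}\sigma(e,v)\ge0\qquad\text{and}\qquad\sum_{v\in e}\sigma(e,v)\le(c+\epsilon)u(e)-\kappa(e).$$

Set $F(e,f):=\sum_{v\in e\cap f}\sigma(e,v)/\deg(v)$. The sum $\sum_f|F(e,f)|$ is at most a constant times $u(e)$, so (4) applies. We have $\sum_fF(e,f)=\sum_{v\in e}\sigma(e,v)$ and $\sum_eF(e,f)\ge0$. Therefore, $0\le(c+\epsilon)\langle u\rangle-\langle\kappa\rangle$. ∎

### 3.4 Building the matching

*Proof of (3).* A Borel graph of maximum degree $\Delta$ has a proper Borel coloring with $\Delta+1$ colors [16]. Thus, we can partition the edges into $kd$ Borel matchings.

Let $u$ be as in Lemma 5. Call $e$ **cheap** if $u(e)>0$ and $\kappa(e)\le(c+2\epsilon)u(e)$. This does not depend on the scaling of $w$. By Lemma 5, the cheap edges carry at least the fraction $\epsilon/(c+2\epsilon)$ of $\langle u\rangle$. Hence, there is a Borel matching $P$ of cheap edges with
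$$\langle u\mathbf 1_P\rangle\ge\frac{\epsilon}{(c+2\epsilon)kd}\langle u\rangle.\tag{7}$$

Define the homogeneous function
$$u'(f):=\max\Big\{0,\ u(f)-\sum_{e\in P\cap\Gamma(f)}u(e)\Big\}.$$
It vanishes on $P$, and $u(f)-u'(f)\le\sum_{e\in P\cap\Gamma(f)}\min\{u(e),u(f)\}$. By (4),
$$\langle\mathbf y\,u\rangle-\langle\mathbf y\,u'\rangle\le\langle\kappa\mathbf 1_P\rangle\le(c+2\epsilon)\langle u\mathbf 1_P\rangle.\tag{8}$$

Suppose that $M'$ is a Borel matching contained in $\{u'>0\}$. Add to it all edges of $P$ that are disjoint from every edge of $M'$. The result $M$ is a Borel matching contained in $\{u>0\}$. Every $f\in M$ satisfies
$$u(f)=u'(f)+\sum_{e\in P\cap\Gamma(f)}u(e),$$
because either $u'(f)>0$ or $f\in P$. Every edge of $P$ meets an edge of $M$, so (4) gives
$$\langle u\mathbf 1_M\rangle\ge\langle u'\mathbf 1_{M'}\rangle+\langle u\mathbf 1_P\rangle.\tag{9}$$

Start with $u_0:=w\mathbf 1_S$ and iterate $u_{i+1}:=u_i'$. By (7), the values $\langle u_i\rangle$ decrease geometrically, so $\langle u_n\rangle\le\epsilon/d$ for some $n$. Beginning with the empty matching for $u_n$, apply (9) in reverse order. By (8) and Lemma 4, the resulting Borel matching $M$ satisfies
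$$\Pr[o\in M]\ \ge\ \frac{\langle\mathbf y\,u_0\rangle-\langle\mathbf y\,u_n\rangle}{c+2\epsilon}\ \ge\ \frac{1-5\epsilon}{(c+2\epsilon)d}\ \ge\ \frac{1-7\epsilon}{cd}.$$

It remains to make $M$ local. Labeled balls generate the Borel sets. Hence, for each $j$ there is an event $L_j$, determined by a labeled ball of finite radius, that differs from $\{o\in M\}$ on a set of measure at most $2^{-j}$. Let $\mathcal B_j$ be the local rule that selects $e$ if $L_j$ holds at $e$ and at no other edge of $\Gamma(e)$.

By the Borel–Cantelli lemma, $L_j$ almost surely agrees with membership in $M$ at the root for all large $j$. Rerootings of null sets are null, so the same holds at every edge of $\Gamma(o)$. Since $M$ is a matching, $\int g_{\mathcal B_j}\,d\nu'$ converges to $\Pr[o\in M]$. Passing from $\nu'$ to $\nu$ costs at most $\zeta$. Thus, for large $j$,
$$\int g_{\mathcal B_j}\,d\nu\ \ge\ \frac{1-9\epsilon}{cd}\ >\ \alpha.$$
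This proves (3) and Proposition 1. ∎
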